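\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\meas}{meas}
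\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rad}{rad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Prime points on hypersurfaces]{Counting prime points on hypersurfaces\\ in fewer than $2^d$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 11P32 (11D45, 11D72, 11L20, 11P55)}

\begin{abstract}
The Hardy--Littlewood formula is proved for the prime zeros of an arbitrary non-singular form of large degree $d$ in at least $c^d$ variables, where $c<2$ is an absolute constant. The proof combines the circle method with the Cotlar--Stein lemma.
\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F\in\ZZ[x_1,\dots,x_n]$ be a non-singular form of degree $d$. Put $\vartheta(x)=\log x$ if $x$ is prime and $\vartheta(x)=0$ otherwise, and write $\vartheta(\x)=\prod_i\vartheta(x_i)$. We study
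$$
N(P)=\sum_{\substack{\x\in[1,P]^n\\ F(\x)=0}}\vartheta(\x),
$$
as the integer $P$ tends to infinity. When $n$ is large enough one expects that
\begin{equation}\label{eq:HL}
N(P)=\mathfrak{S}\mathfrak{I}P^{n-d}+O_{A,F}\big(P^{n-d}(\log P)^{-A}\big)
\end{equation}
for every $A>0$. Here $\mathfrak{S}=\sum_{q\geq 1}\sum_{b\in(\ZZ/q\ZZ)^*}C(b,q)$ and $\mathfrak{I}=\int_\RR I(\xi)\,\mathrm{d}\xi$, with
$$
C(b,q)=\varphi(q)^{-n}\sum_{\x\in((\ZZ/q\ZZ)^*)^n}e(bF(\x)/q),\qquad
I(\xi)=\int_{[0,1]^n}e(\xi F(\x))\,\mathrm{d}\x .
$$

In applications of the circle method to general forms, each unit of degree has traditionally doubled the number of variables. For integer zeros, Birch \cite{Birch} needs $n>(d-1)2^d$, which Diao and Wurzinger \cite{DW} have recently reduced to $n\geq 2^{d+1}-3$. For rational points on hypersurfaces of bidegree $(d_1,d_2)$ in $\PP^{n-1}\times\PP^{n-1}$, Schindler \cite{Sch} needs $n>3\cdot 2^{d_1+d_2}d_1d_2+1$. Browning and Hu \cite{BH} showed that this is far from the truth in bidegree $(2,2)$, where $n>35$ is enough. Our aim is to attack the exponential growth itself.

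For prime zeros the two settings meet, since sieving replaces $F$ by the form $F(u_1v_1,\dots,u_nv_n)$ of bidegree $(d,d)$. Cook and Magyar \cite{CM} proved \eqref{eq:HL} when $n$ exceeds a tower of exponentials in $d$. Yamagishi \cite{Y} and Liu--Zhao \cite{LZ} were able to work with $d^{O(1)}4^d$ variables, and Diao and Yamagishi \cite{DY} have obtained the asymptotic formula for $n\geq 24d^42^d$. We shall lower the base below $2$.

\begin{thm}\label{t:1}
There are absolute constants $c<2$ and $d_*$ with the following property. If $F\in \ZZ[x_1,\dots,x_n]$ is a non-singular form of degree $d\geq d_*$ and $n\geq c^d$, then \eqref{eq:HL} holds. Moreover, $\mathfrak{S}\mathfrak{I}>0$ provided that $F$ has a zero in $(0,1)^n$ and in $(\ZZ_p^*)^n$ for every prime $p$.
\end{thm}

Thus prime zeros can be counted with exponentially fewer variables than \cite{DW} requires for integer zeros. The theorem has clear limits. We have not computed $c$, which our argument leaves very close to $2$. Nothing new is obtained in small degree, and in particular for biquadratic hypersurfaces. We also remain far from a polynomial bound, such as Hase-Liu \cite{HL} has proved over function fields with a large constant field.

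The dilated van der Corput method of \cite{DW} will allow us to stop after $(1-\eta)d$ differencing steps, for all but a few frequencies $\alpha$. It does not tolerate prime weights, and removing them by Cauchy's inequality may destroy the form, as it does when $F$ is diagonal. We therefore split the variables into three blocks. Summing over the third block gives a matrix $\mathbf{T}_\alpha$, with rows and columns indexed by the other two. In \S\ref{s:pairs} we apply the method of \cite{DW} to two frequencies at once, and find that a typical $\mathbf{T}_\alpha$ is almost orthogonal to $\mathbf{T}_{\alpha'}$ for all $\alpha'$ outside a set of measure $P^{-d+O(\eta d)}$. By the Cotlar--Stein lemma it is then enough to save $P^{\delta d}$ in the entries of $\mathbf{T}_\alpha$, for a small constant $\delta$, instead of the usual $P^d$. Such a saving is obtained in \S\S\ref{s:vin}--\ref{s:primes} with only $d/2$ differencing steps. Half of the degree is removed beforehand by a version of Vinogradov's method with $\kappa d$ shift parameters, for a small constant $\kappa$.

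\section{Preliminaries}\label{s:prelim}

Throughout the paper $d$ is large and $n\geq 2^{9d/10}$. Implied constants may depend on $F$, and so may $C$, whose value can change from line to line. We put $\LL=\log P$. The letter $\ell$ denotes a prime. We write $\bu\circ\bv$ for the coordinatewise product, $\partial_\h=\h\cdot\nabla$, and $\Delta_\h f(\w)=f(\w+\h)-f(\w)$. The symbols $\EE$ and $\Prob$ refer to independent uniform variables on finite sets. A box is a product of intervals. The \emph{rank} of a form $G$ is the codimension of the variety $\nabla G=\mathbf{0}$.

\subsection{Counting lemmas}

We shall use two standard facts without comment. First, let $X$ be an affine variety whose equations are homogeneous for some positive weights. Every component of $X$ contains the origin. Hence the codimension of $X$ is at least that of $X\cap\Lambda$ in $\Lambda$, for any linear subspace $\Lambda$, and deleting $t$ equations lowers it by at most $t$. Second, a variety of bounded degree and codimension $r$ contains a proportion $O(L^{-r})$ of the integer points in a box with sides at least $L$. For a variety modulo $\ell$ the proportion is $O(\min(L,\ell)^{-r})$.

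Since $F$ is non-singular, any $t$ of its partial derivatives define a variety of codimension $t$. Suppose that the variables are written as $(\y,\z)$, with $\z$ indexed by a set $I$. Then
\begin{equation}\label{eq:bil}
u_i\,(\partial_iF)(\y,\bu\circ\bv)=0\qquad (i\in I)
\end{equation}
defines a variety of codimension at least $|I|/2$. Indeed, on each component half of the $u_i$ or half of the $\partial_iF$ vanish, and all fibres of $(\bu,\bv)\mapsto\bu\circ\bv$ have the same dimension. The same holds if $\y$ is also replaced by a product.

\begin{lem}\label{lem:lct}
Fix integer polynomials $f_i(\w)$ of degree at most $g$ which define a variety of codimension at least $r$. The proportion of $\w\bmod \ell^\nu$ at which they all vanish is $O(\ell^{-\nu r/(2g)})$, uniformly in $\ell^\nu$. The set of real $\w\ll 1$ with $\max|f_i(\w)|\leq t$ has measure $O(t^{r/(2g)})$.
\end{lem}

\begin{proof}
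Take a complex common zero and restrict to a general $r$-dimensional affine subspace through it. The zero becomes isolated, with multiplicity at most $g^r$ by B\'ezout's theorem. By de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}, a zero-dimensional ideal in $r$ variables with log canonical threshold $\lambda$ has multiplicity at least $(r/\lambda)^r$. The threshold does not increase on restriction, and so the ideal $(f_i)$ has threshold at least $r/g$ everywhere.

A log resolution now shows that $\max|f_i|^{-r/(2g)}$ is locally integrable over $\RR$ and over each $\QQ_\ell$. For all but finitely many $\ell$, Denef's formula for ideals \cite{VZ} expresses its integral over the $\ell$-adic integers as a bounded number of terms, each of which is $O(\prod_j(\ell^{\nu_j-N_jr/(2g)}-1)^{-1})$. Here $(N_j,\nu_j)$ are numerical data of the resolution, so that $\nu_j-N_jr/(2g)\geq\nu_j/2\geq 1/2$. The integrals are therefore bounded uniformly in $\ell$, and Markov's inequality completes the proof.
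\end{proof}

\begin{lem}\label{lem:box}
Fix integer polynomials $f_i(\bp,\w)$ of degree at most $g$ which are linear forms in $\bp=(p_1,\dots,p_K)$. Suppose that they define a variety of codimension at least $r\geq 4gK$ in $\w$, for every non-zero $\bp\in\CC^K$. Let $\bp\in\ZZ^K$ be primitive and let $\w$ run over a box with sides at least $L$. Then for any $m\geq 1$ we have
$$
\Prob\big(m\mid f_i(\bp,\w)\text{ for all }i\big)\ll\min(m,L)^{-r/(10g)}.
$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:lct} on each chart $p_j=1$, with the other $p_i$ counted among the variables. For an individual primitive $\bp$, it follows that the proportion of solutions $\w\bmod\ell^\nu$ is $O(\ell^{\nu K-\nu r/(2g)})=O(\ell^{-\nu r/(4g)})$.

We may assume that $X=\min(m,L)$ is large. Suppose that $m$ has a prime factor $\ell>X^{1/2}$. The hypothesis on the codimension persists modulo large primes, so that the probability is $O(X^{-r/2})$. Otherwise $m$ has a divisor $m_0\in[X^{1/2},X]$, and the Chinese remainder theorem gives the bound $O(C^{\omega(m_0)}m_0^{-r/(4g)})$.
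\end{proof}

\subsection{Differencing}

Given a lattice $\Gamma=a_1\ZZ\times\dots\times a_N\ZZ$, lengths $V_i\geq a_i$ and a real polynomial $f$, we put
$$
\langle f\rangle=\prod_{i=1}^N\frac{a_i}{V_i}\cdot\sup_{\mathcal{B}}\Big|\sum_{\w\in\Gamma\cap\mathcal{B}}e(f(\w))\Big|.
$$
The supremum is over boxes in the region $|w_i|\leq CV_i$, where $C$ may be larger on the right hand side of an inequality than on the left. By partial summation, $\langle f\rangle$ changes by a bounded factor if we add to $f$ a polynomial in the $w_i/V_i$ with bounded degree and coefficients.

Let each $\h_j$ run over the points of some lattice $m_j\Gamma$ in a box which is centred at the origin and has sides $O(V_i)$. Van der Corput's inequality states that
\begin{equation}\label{eq:vdc}
\langle f\rangle^{2^t}\ll\EE_{\h_1,\dots,\h_t}\langle\Delta_{\h_1}\cdots\Delta_{\h_t}f\rangle .
\end{equation}
We also need Weyl's inequality combined with Davenport's shrinking lemma. The following is \cite[Lemmas 2.1--2.4]{Birch}, applied to cubes of side $L$ in the coordinates $w_i/a_i$. The implied constant depends only on $N$, $D$ and $C$.

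\begin{lem}\label{lem:birch}
Let $D\geq 2$ and $\deg f\leq D$. Suppose that $1\leq H\leq L\leq\min V_i/a_i$. Let $\h_1,\dots,\h_{D-1}$ run over the $\h\in\Gamma$ with $|h_i|\leq a_iH$. Then
$$
\langle f\rangle^{2^{D-1}}\ll(\log 2L)^N\Prob\big(\|a_i\partial_i\partial_{\h_1}\cdots\partial_{\h_{D-1}}f\|<H^{D-1}L^{-D}\text{ for all }i\big).
$$
\end{lem}

\section{Vinogradov's method in many dimensions}\label{s:vin}

We shall meet polynomials of degree $d_0\in\{d,2d\}$. For absolute constants $\kappa,\sigma>0$ we put
$$
j_1=d_0-\lfloor d/2\rfloor,\quad j_2=d_0-\lfloor d/4\rfloor,\quad k=\lfloor\kappa d\rfloor,\quad s=\lfloor\sigma d\rfloor,\quad M=\binom{j_2-1+k-2s}{k-2s}.
$$
First choose $\kappa<1$ so small that $\binom{2d+k}{k}\leq 2^{d/100}$ for large $d$. The exponential rate of growth of $\binom{j_2+k}{k}$ is strictly larger than that of $\binom{j_1+k}{k}$. Hence we can choose $\sigma<\kappa/4$ so small that
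\begin{equation}\label{eq:M}
j_1\binom{j_1+k}{k}\leq M\leq 2^{d/100},
\end{equation}
for both values of $d_0$ and all large $d$.

Let $\bt=(\bt_1,\dots,\bt_{2M})$, with each $\bt_i$ running over $\{1,\dots,T\}^k$. For a multi-index $\mu$ we set
$$
p_\mu=\sum_{i\leq M}\bt_i^\mu-\sum_{i>M}\bt_i^\mu\ll T^{|\mu|}.
$$
Given vectors $\bc_1,\dots,\bc_k$ and a polynomial $f$, define
$$
f^{[j]}=\sum_{|\mu|=j}\frac{p_\mu}{\mu!}\,\partial_{\bc_1}^{\mu_1}\cdots\partial_{\bc_k}^{\mu_k}f .
$$
If $f$ has integer coefficients then so does the factor multiplying each $p_\mu$.

\begin{lem}\label{lem:moment}
Let $\bc_1,\dots,\bc_k\in\Gamma$ have $i$th coordinates $O(V_i/T)$. Then
$$
\langle f\rangle^{2M}\ll T^M\,\EE_\bt\Big(\mathbf{1}(p_\mu=0\text{ for }|\mu|<j_1)\Big\langle\sum_{j\geq j_1}f^{[j]}\Big\rangle\Big).
$$
\end{lem}

\begin{proof}
Let $g=\mathbf{1}_{\mathcal{B}}e(f)$ and write $\bc(\bt_i)=\sum_l t_{i,l}\bc_l$. We have $\sum_\w g(\w)=\sum_\w\EE_{\bt_1}g(\w+\bc(\bt_1))$, where only $w_i\ll V_i$ contribute. By H\"older's inequality it suffices to estimate
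$$
\EE_\w\Big|\EE_{\bt_1,\dots,\bt_M}\prod_{i\leq M}g(\w+\bc(\bt_i))\Big|^2 .
$$
Sort $(\bt_1,\dots,\bt_M)$ according to the values of $\sum_{i\leq M}\bt_i^\mu$ for $|\mu|<j_1$. There are $O(T^M)$ classes, by \eqref{eq:M}. Apply Cauchy's inequality to the sum over classes and open the square. The lemma follows from Taylor's formula, since an intersection of boxes is a box.
\end{proof}

The next result is a weak mean value estimate which holds over every field.

\begin{lem}\label{lem:mean}
Let $\mathbb{F}$ be a field in which $1,\dots,T$ are distinct. The probability that $p_\mu=0$ in $\mathbb{F}$ for all $|\mu|\leq j_2$ is $O(T^{-sM})$, uniformly in $\mathbb{F}$.
\end{lem}

\begin{proof}
Write $\bt_i=(\bt_i',\bt_i'')$, where $\bt_i'$ consists of the first $s$ coordinates. Let $\nu(\bt'')$ be the vector of monomials of degree less than $j_2$ in the other $k-s$ coordinates.

We claim that the set $X$ of $\bt''$ for which $\nu(\bt'')$ lies in a given subspace of dimension less than $M$ has $O(T^{k-2s})$ elements. For any term order, the standard monomials of the ideal of $X$ form a basis for the functions on $X$. They are closed under taking divisors and their exponents are less than $T$. Only $O(T^{k-2s})$ such monomials have at most $k-2s$ exponents exceeding $j_2$. Any other standard monomial would have $M$ divisors of degree less than $j_2$, and these would be independent on $X$. This is impossible, and the claim follows.

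If $\nu(\bt_1''),\dots,\nu(\bt_{2M}'')$ have rank less than $M$, then at least $M$ of them lie in the span of their predecessors. By the claim, this has probability $O(T^{-sM})$. Suppose instead that the rank is at least $M$. The equations $p_\mu=0$ include $\sum_i\pm t_{i,l}'\,\nu(\bt_i'')=\mathbf{0}$ for each $l\leq s$. These are $s$ linear systems of rank at least $M$ in disjoint sets of variables. They hold with probability at most $T^{-sM}$.
\end{proof}

Let $G$ be a form of degree $d_0$ and let $D=d_0-j\geq 2$. Suppose that the $p_\mu$ with $|\mu|=j$ are complex numbers, not all zero. Then the equations
\begin{equation}\label{eq:system}
\partial_i\partial_{\h_1}\cdots\partial_{\h_{D-1}}G^{[j]}=0\qquad(1\leq i\leq N)
\end{equation}
define a variety in $(\bc_1,\dots,\bc_k,\h_1,\dots,\h_{D-1})$ whose codimension is at least the rank of $G$. To see this, choose $\boldsymbol{\xi}\in\CC^k$ with $\sum_{|\mu|=j}p_\mu\boldsymbol{\xi}^\mu/\mu!\neq 0$, and restrict to $\bc_l=\xi_l\w$ and $\h_l=\w$. By Euler's identity the equations become $\nabla G(\w)=\mathbf{0}$.

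\begin{lem}\label{lem:robust}
Take $\Gamma=\ZZ^N$ and $V_i=L$. Let $\Psi$ be an integral form of degree $d_0$, with coefficients $O(L^{d/100})$ and rank at least $2^{3d/5}$. Suppose that
\begin{equation}\label{eq:minor}
\|q\beta\|\geq L^{-d/5}\quad\text{for }1\leq q\leq L^{d/20}.
\end{equation}
If $f-\beta\Psi$ has degree less than $d_0$, then $\langle f\rangle\ll(\log 2L)^CL^{-s/1000}$.
\end{lem}

\begin{proof}
We may assume that $L$ is large. Put $T=\lfloor L^{1/200}\rfloor$ and $H=L^{1/100}$, and average Lemma \ref{lem:moment} over $|\bc_l|\leq H$. By Lemma \ref{lem:mean}, the $\bt$ with $p_\mu=0$ for all $|\mu|\leq j_2$ contribute $O(T^{M-sM})$.

For any other relevant $\bt$, let $j\in[j_1,j_2]$ be the least order of a non-zero $p_\mu$. The polynomial $\sum_{i\geq j}f^{[i]}$ has degree at most $D=d_0-j$, where $\lfloor d/4\rfloor\leq D\leq d/2$, and its part of degree $D$ is $\beta\Psi^{[j]}$. Apply Lemma \ref{lem:birch}. The integers on the left of \eqref{eq:system}, formed with $\Psi$, are $O(L^{d/100}(TH)^{2d})=O(L^{d/25})$, and $H^{D-1}L^{-D}\leq L^{-d/5}$. Thus \eqref{eq:minor} forces all of them to vanish. This has probability $O(H^{-2^{3d/5}})$, whose $2^{D-1}$th root is $O(T^{-sM})$ by \eqref{eq:M}. Hence $\langle f\rangle^{2M}\ll(\log L)^CT^{M-sM}$, which is more than enough.
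\end{proof}

\section{Exponential sums over primes}\label{s:primes}

Define the height of $\alpha\in\RR/\ZZ$ by
$$
\hgt(\alpha)=\min_{b,q}\,q\big(1+P^d\|\alpha-b/q\|\big).
$$
The set on which $\hgt(\alpha)\leq X$ has measure $O(X^2P^{-d})$. We fix the absolute constants
$$
\ve=\sigma/20000,\qquad\gamma=\ve/1000,\qquad\delta=\gamma\sigma/5000 .
$$
Split the variables as $(\y,\z)$, where $\z$ has $n_0\geq n/3$ coordinates, and put
$$
\cS(\alpha)=\EE_{|\y|\leq 2P}\Big|P^{-n_0}\sum_{\z\in[1,P]^{n_0}}\vartheta(\z)e(\alpha F(\y,\z))\Big|.
$$
This section is devoted to the following estimate.

\begin{thm}\label{t:2}
We have $\cS(\alpha)\ll\LL^C\hgt(\alpha)^{-3}$ if $\hgt(\alpha)\leq P^{\ve d}$, and $\cS(\alpha)\ll\LL^CP^{-\delta d}$ otherwise.
\end{thm}

\subsection{Removing the prime weights}\label{s:vaughan}

Let $1\leq U_0\leq P^{1/3}$. We claim that $\vartheta\mathbf{1}_{[1,P]}$ is an integral, against a complex measure of total mass $O(\LL^C)$, of functions $\psi$ of three types.
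\begin{enumerate}
\item[(0)] $|\psi|\leq 1$ and $\psi$ is supported on $O(P^{1/2})$ integers in $[1,P]$.
\item[(I)] $\psi(z)=\sum_{av=z\leq P}c_1(a)\mathbf{1}_J(v)$, where $a\leq U_0$ and $J$ is an interval.
\item[(II)] $\psi(z)=\sum_{uv=z}c_1(u)c_2(v)$, where $u\leq U$, $v\leq 2P/U$ and $U_0<U\leq P^{2/3}$.
\end{enumerate}
Here $|c_1|,|c_2|\leq\tau$, the divisor function. Indeed, Vaughan's identity with both cut-offs at $P^{1/3}$ reads
$$
\Lambda=\Lambda_{\leq}+\mu_{\leq}*\log-(\mu_{\leq}*\Lambda_{\leq})*1+\Lambda_{>}*(\mu_{>}*1).
$$
The first term and the proper prime powers give type 0. In the other terms the first factor is supported on $u\leq P^{2/3}$. The range $u\leq U_0$ gives type I, on writing $\log v=\int_1^P\mathbf{1}_{v>t}\,\mathrm{d}t/t$. We split the rest into ranges $U/2<u\leq U$. The condition $uv\leq P$ is detected exactly by a trapezoidal function of $\log uv$ whose Fourier transform has $L^1$-norm $O(\LL)$, and this gives type II.

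Insert this decomposition in each coordinate of $\z$, and let $\psi_i$ be the functions in a term which makes the largest contribution. Each satisfies $|\psi_i|\leq\tau^3$ and is supported in $[1,2P]$. Given any subset $I$ of the coordinates of $\z$, we absorb the others into $\y$ by Cauchy's inequality. Thus
\begin{equation}\label{eq:I}
\cS(\alpha)^2\ll\LL^C\,\EE_{|\y|\leq 2P}\Big|P^{-|I|}\sum_{\z\in\ZZ^I}\prod_{i\in I}\psi_i(z_i)\,e(\alpha F(\y,\z))\Big|^2 .
\end{equation}
We shall always choose $|I|\geq\gamma n/6$, with all the $\psi_i$ for $i\in I$ of the same type. For type 0 the right hand side is $O(\LL^CP^{-|I|})$, which is satisfactory. For type I we fix the $a_i\leq U_0$ and open the square, to obtain
\begin{equation}\label{eq:typeI}
\cS(\alpha)^2\ll\LL^C\langle\alpha G\rangle,\qquad G(\w)=F(\y,\z)-F(\y,\z').
\end{equation}
Here $\w=(\y,\z,\z')$, all $V_i$ are equal to $P$, and $\Gamma$ is defined by $a_i\mid z_i,z_i'$. For type II we remove the weights on $\bv$ and then on $\bu,\bu'$ by Cauchy's inequality, to obtain
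\begin{equation}\label{eq:typeII}
\cS(\alpha)^4\ll\LL^C\,\EE_{\bu,\bu'}\langle\alpha G\rangle,\qquad G(\w)=F(\y,\bu\circ\bv)-F(\y,\bu'\circ\bv).
\end{equation}
Here $1\leq u_i,u_i'\leq U_i$ and $\w=(\y,\bv)$ runs over $\Gamma=\ZZ^n$. The lengths are $V_i=P$ for $\y$ and $V_i=P/U_i\geq P^{1/3}$ for $\bv$.

\subsection{Large height}

Suppose that $\hgt(\alpha)>P^{\ve d}$ and take $U_0=P^\gamma$. Let $L$ be either $P^\gamma$ or $P^{100\gamma}$. We first find a power of two $\lambda\leq P^{1-\ve/2}$ such that $\beta=\alpha\lambda^d$ satisfies \eqref{eq:minor}.

If $\lambda=1$ fails, then $\alpha=b/q+\theta$ with $q\leq L^{d/20}$ and $|\theta|<L^{-d/5}$. The bound for the height gives $|\theta|\geq P^{-d+\ve d/2}$. Hence we may choose $\lambda$ with $2^{-d}L^{-d/8}<|\theta|\lambda^d\leq L^{-d/8}$. For $1\leq q'\leq L^{d/20}$ we then have $q'|\theta|\lambda^d<1/(2q)$, so that $\|q'\beta\|\geq|\theta|\lambda^d\geq L^{-d/5}$, as required.

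For type I we take $L=P^{100\gamma}$. Write $\z=\ba\circ\bv$ and $\z'=\ba\circ\bv'$ in \eqref{eq:typeI}. Since $\lambda L\leq P^{1-\gamma}$, we can split the range of each coordinate of $(\y,\bv,\bv')$ into $O(P/(a_iL))$ progressions of difference $\lambda$, with at most $L$ terms. On each product of progressions the leading part of the phase is $\beta\Psi$, where $\Psi=F(\y,\ba\circ\bv)-F(\y,\ba\circ\bv')$. This has coefficients $O(L^{d/100})$ and rank at least $|I|$, so that Lemma \ref{lem:robust} applies with $d_0=d$.

For type II we take $L=P^\gamma$. When choosing $I$ by the pigeonhole principle we may also arrange that $U<U_i\leq UP^\gamma$ for all $i\in I$, for some $U\geq L$. We can then write $\lambda=\lambda_1\lambda_2$, with $\lambda_1L\leq U_i$ and $\lambda_2L\leq P/U_i$ for all $i\in I$. In \eqref{eq:I} the average over $\y$ is majorised by the average over $\y=\y_0+\lambda\bu_1\circ\bv_1$, where $|\y_0|\leq 3P$ and $\bu_1,\bv_1$ have coordinates in $[1,L]$. Two applications of Cauchy's inequality give
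$$
\cS(\alpha)^4\ll\LL^C\,\EE\,e\big(\alpha\{F(\y,\bu\circ\bv)-F(\y,\bu'\circ\bv)-F(\y,\bu\circ\bv')+F(\y,\bu'\circ\bv')\}\big).
$$
Fix $\y_0,\bu',\bv'$ and split $\bu,\bv$ into progressions $\bu_0+\lambda_1\bu_2$ and $\bv_0+\lambda_2\bv_2$, with at most $L$ terms in each coordinate. The phase has degree $2d$ in $(\bu_1,\bv_1,\bu_2,\bv_2)$, and its leading part is $\beta\Psi$, with
$$
\Psi=F(\bu_1\circ\bv_1,\bu_2\circ\bv_2)-F(\bu_1\circ\bv_1,\mathbf{0}).
$$
This has rank at least $|I|/2$, by \eqref{eq:bil}. Hence Lemma \ref{lem:robust} applies with $d_0=2d$.

In both cases $\cS(\alpha)^4\ll\LL^CP^{-\gamma s/1000}$, which proves the second part of Theorem \ref{t:2}.

\subsection{Small height}

Now let $\alpha=b/q+\theta$, with $\gcd(b,q)=1$ and $\hgt(\alpha)=q(1+Z)\leq P^{\ve d}$, where $Z=P^d|\theta|$. We may assume that the height is large. Put
$$
Y=\min(\hgt(\alpha),P),\qquad W=Y^{1/(1000d)},\qquad U_0=W^{1/d^3},\qquad r=\lceil n/20\rceil ,
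$$
and note that $\hgt(\alpha)\leq Y^{\ve d}$. We choose $|I|\geq n/9$ in \S\ref{s:vaughan}. Let $\cT$ denote $\langle\alpha G\rangle$ for type I and $\EE_{\bu,\bu'}\langle\alpha G\rangle$ for type II. It will suffice to show that
\begin{equation}\label{eq:goal}
\cT\ll\LL^CY^{-s/1000},
\end{equation}
since $s/1000\geq 12\ve d$.

We treat the two types together. For type II, the parameters $\bu,\bu'$ are included among the variables in every probability and every codimension, while derivatives are taken only in $\w$. Then $G$ is a form of degree $d$ in $\w$, and $\nabla G=\mathbf{0}$ has codimension at least $r$. For type II this follows from \eqref{eq:bil}, on putting $\bu'=\mathbf{0}$. Multiplying each $w_i$ by $V_i$, and each $u_i,u_i'$ by $U_i$, multiplies $G$ by $P^d$.

\begin{lem}\label{lem:res}
Let $f_i$, indexed by some of the coordinates of $\Gamma$, be as in Lemma \ref{lem:box}, with $g=3d$, with $K\leq 2^{d/100}$, with codimension at least $r/2$, and with $\bp$ primitive. Suppose that the variables, apart from $\bu,\bu'$, are at most $2d$ vectors in $\Gamma$, each running over a box centred at the origin with sides at least $a_iW$. Suppose that the $f_i$ are linear in one of these vectors. If $m\geq W^{1/2}$, then
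$$
\Prob(m\mid a_if_i\text{ for all }i)\ll U_0^{-r/(60d)}.
$$
\end{lem}

\begin{proof}
For type II all $a_i$ equal $1$ and $U_i>U_0$, so that this is Lemma \ref{lem:box}. For type I let $A\leq U_0^{2n}$ be the index of $\Gamma$. Replacing $\Gamma$ by $\ZZ^N$ costs a factor $O(A^{2d})$. The conditions leave at most $A$ possible values for the vector $(f_i)$ modulo $m$. By linearity, the probability of any one value is $O(1)$ times that of the value zero, once one box has been doubled. Lemma \ref{lem:box} now gives the bound $O(A^{2d+1}W^{-r/(120d)})$. This suffices, since $A^{2d+1}\leq W^{120r/d^2}$.
\end{proof}

\subsubsection*{The case $\rad(q)\geq Y^{1/100}$}
Here $q$ has a square-free divisor $q_0>Y^{1/200}$ which is either prime or at most $Y^{1/100}$. Take $T=\min(q_0,\lfloor Y^{1/100}\rfloor)$ and average Lemma \ref{lem:moment}, with $d_0=d$, over the $\bc_l\in\Gamma$ with coordinates at most $a_iW$ in absolute value. As a polynomial in the $w_i/V_i$, the term $\theta\sum_{j\geq j_1}G^{[j]}$ has coefficients
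$$
\ll Z(TWU_0P^{-1/3})^{j_1}\ll 1 .
$$
We may therefore replace $\alpha$ by $b/q$ on the right hand side. Put
$$
Q_j=\frac{q}{\gcd(q,\;p_\mu:|\mu|\leq j)},
$$
so that $Q_{j-1}\mid Q_j$, and $Q_{j_1-1}=1$ for the relevant $\bt$.

Suppose first that $Q_{j_2}\leq W^d$. Then a divisor $q_1\geq q_0^{4/5}$ of $q_0$ divides $p_\mu$ for all $|\mu|\leq j_2$. If $q_0$ is prime then $q_1=q_0\geq T$ and we apply Lemma \ref{lem:mean} directly. Otherwise $T=q_0$, and we apply it independently for each prime factor of $q_1$. In either case these $\bt$ have probability $O(T^{-sM/2})$.

For any other $\bt$, let $j\in[j_1,j_2]$ be least such that $Q_j>W^j$. Then $Q_{j-1}\leq W^d$ and $m=Q_j/Q_{j-1}>W$. Apply \eqref{eq:vdc} once, with shift $Q_{j-1}\h_1$, where $\h_1\in\Gamma$ has coordinates at most $a_iW$ in absolute value. (A similar step occurs in work of Browning and Heath-Brown \cite{BHB}.) This removes the terms of order less than $j$, modulo $1$. With $D=d-j$, we are left with a polynomial of degree at most $D-1$, whose part of degree $D-1$ is $(bQ_{j-1}/q)\partial_{\h_1}G^{[j]}$.

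Apply Lemma \ref{lem:birch} with $L=P^{1/5}$ and $H=P^{1/10}$. Since $H^{D-2}L^{1-D}=P^{-D/10}<1/q$, the inequalities there are congruences. Let $p_*$ be the greatest common divisor of the $p_\mu$ of order $j$. The fraction $bQ_{j-1}p_*/q$ has denominator $m$ in lowest terms. Hence the congruences read $m\mid a_if_i$, where $p_*f_i$ is the left hand side of \eqref{eq:system}. The argument following \eqref{eq:system} shows that Lemma \ref{lem:res} applies. Since $D\leq d/2$, we conclude that
$$
\cT^{2M}\ll\LL^CT^M\big(T^{-sM/2}+U_0^{-r/(60d\,2^{d/2})}\big)\ll\LL^CT^{M-sM/2},
$$
by \eqref{eq:M}. This gives \eqref{eq:goal}.

\subsubsection*{The case $\rad(q)<Y^{1/100}$}
Here Taylor's formula lowers the degree for us. Let $D_0=\lfloor d/2\rfloor$ and put
$$
m_0=\prod_{\ell^\nu\|q}\ell^{\lceil\nu/D_0\rceil},\qquad\rho=(1+Z)^{-1/D_0},\qquad q_j=\frac{q}{\gcd(q,m_0^j)},\qquad Z_j=(1+Z)\rho^j .
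$$
We have $m_0/\rho\leq\rad(q)\hgt(\alpha)^{1/D_0}\leq Y^{1/50}$. Thus $q_2Z_2\geq Y^{1/2}\geq W^{D_0}$, while $q_{D_0}Z_{D_0}=1$. Let $D\in[2,D_0-1]$ be largest such that $q_DZ_D\geq W^{D_0-D}$, and let $m=q_D/q_{D+1}$, which divides $m_0$. Then
\begin{equation}\label{eq:gap}
q_{D+1}Z_{D+1}\leq W^d,\qquad m/\rho\geq W .
\end{equation}

Apply \eqref{eq:vdc} with shifts $m_0\h_1,\dots,m_0\h_{D-1}$, where $\h_l\in\Gamma$ has $i$th coordinate at most $\rho V_i/m_0$ in absolute value. In the remaining sum we shift $\w$ by the vector with coordinates $m_0q_{D+1}a_it_i$, and average over
$$
0\leq t_i<L_i=\frac{\rho V_i}{Z_{D+1}m_0q_{D+1}a_i}.
$$
Note that $L_i\geq P^{1/4}$. Fix $\w$ and expand the phase in the $D$ shifts. A term which depends on the $t_i$ involves every shift. If it has total degree more than $D$ in them, then it is $\alpha$ times a multiple of $m_0^{D+1}q_{D+1}$, and so of $q$. The sum of these terms is therefore congruent modulo $1$ to a polynomial in the $t_i/L_i$ with coefficients $O(Z\rho^{D+1}/Z_{D+1})=O(1)$, which we remove by partial summation. There remains the linear phase $\sum_i\xi_it_i$, where
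$$
\xi_i=\alpha m_0^Dq_{D+1}a_if_i,\qquad f_i=\partial_i\partial_{\h_1}\cdots\partial_{\h_{D-1}}G(\w).
$$
It follows that
$$
\cT^{2^{D-1}}\ll\EE\prod_i\min\big(1,(L_i\|\xi_i\|)^{-1}\big),
$$
where the average includes the $\w\in\Gamma$ with $|w_i|\leq CV_i$.

The product is at most $W^{-r/8}$ unless $\|\xi_i\|\leq W^{1/4}/L_i$ for all $i$ in a set $J$ which omits at most $r/2$ indices. For such a set the $f_i$ with $i\in J$ define a variety of codimension at least $r/2$, as one sees on putting $\h_l=\w$. Let $\widetilde f_i\ll 1$ be the value of $f_i$ after each variable has been divided by its nominal size, namely $U_i$, $V_i$ or $\rho V_i/m_0$. Then
$$
\xi_i=\frac{b'a_if_i}{m}\pm\frac{Z}{1+Z}\cdot\frac{\widetilde f_i}{\rho L_i},
$$
with $b'$ coprime to $m$. Both the last term and $W^{1/4}/L_i$ are $o(1/m)$. Hence
$$
m\mid a_if_i\quad\text{and}\quad\frac{Z}{1+Z}|\widetilde f_i|\leq\rho W^{1/4}\qquad(i\in J).
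$$

If $m\geq W^{1/2}$ we apply Lemma \ref{lem:res} with $K=1$. Otherwise \eqref{eq:gap} gives $\rho\leq W^{-1/2}$, so that $Z\geq 1$ and $\widetilde f_i\ll W^{-1/4}$. The rescaled variables lie on a grid of mesh $O(1/U_0)$ in a bounded region. On the cell attached to such a point we have $\widetilde f_i\ll 1/U_0$ for $i\in J$. By Lemma \ref{lem:lct}, the probability is $O(U_0^{-r/(12d)})$. In all cases $\cT^{2^{D-1}}\ll U_0^{-r/(60d)}$, which is stronger than \eqref{eq:goal}. This completes the proof of Theorem \ref{t:2}.

\section{Pairs of frequencies}\label{s:pairs}

Both lemmas in this section adapt arguments of Diao and Wurzinger \cite[\S\S2--3]{DW}. Put
$$
\eta=\delta/30,\qquad t=\lfloor(1-\eta)d\rfloor .
$$
We fix $c$ with $2^{1-\eta}<c<2$ and assume from now on that $n\geq c^d$. Choose a prime $\ell\in(P^\eta,2P^\eta]$. Let $\cQ$ be the set of integers $\ell m_1\cdots m_t$ with $P^{1-\eta}/2<m_i\leq P^{1-\eta}$. Its elements have order of magnitude $Q=\ell P^{(1-\eta)t}=o(P^d)$, and the divisor bound gives $\#\cQ\geq P^{d-3\eta d}$.

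We call a pair $(\alpha,\alpha')$ \emph{good} if there exist $q\in\cQ$ and integers $b\not\equiv b'\bmod\ell$ such that
$$
\|\alpha-b/q\|\leq P^{-d},\qquad\|\alpha'-b'/q\|\leq P^{-d}.
$$

\begin{lem}\label{lem:good}
Split the variables as $(\x,\y)$, where $\x$ has $n_1\geq n/4$ coordinates. Let $\omega$ be a fixed smooth function of compact support. If $(\alpha,\alpha')$ is good, then
$$
\EE_{|\y|,|\y'|\leq 2P}\Big|P^{-n_1}\sum_\x\omega(\x/P)e\big(\alpha F(\x,\y)-\alpha'F(\x,\y')\big)\Big|^2\ll P^{-4d-4}.
$$
\end{lem}

\begin{proof}
Majorise the outer average by a smooth one, open the square, and absorb the errors $\alpha-b/q$ and $\alpha'-b'/q$ into the weight. We must bound
$$
\Sigma=P^{-2n}\sum_\w\omega_0(\w/P)e(G(\w)/q),
$$
where $\w=(\x,\x',\y,\y')$, the weight $\omega_0$ has bounded support and bounded derivatives of each order, and
$$
G=b\{F(\x,\y)-F(\x',\y)\}-b'\{F(\x,\y')-F(\x',\y')\}.
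$$
On the subspace $\y=\y'$ the $\x$-derivatives of $G$ are $b-b'$ times those of $F$. Since $F$ is non-singular modulo $\ell$ for large $P$, the rank of $G$ modulo $\ell$ is at least $n_1$.

Write $q=\ell m_1\cdots m_t$ and apply van der Corput's inequality with shifts $m_i\h_i$, where $|\h_i|\leq P^\eta$. The weights keep their properties, and the phase becomes $G_\h/\ell$, where
$$
G_\h=\frac{\Delta_{m_1\h_1}\cdots\Delta_{m_t\h_t}G}{m_1\cdots m_t}.
$$
This is an integer polynomial of degree at most $d-t$, whose part of degree $d-t\geq 2$ is $G_\h^*=\partial_{\h_1}\cdots\partial_{\h_t}G$. Poisson summation gives
$$
|\Sigma|^{2^t}\ll P^{-n}+\EE_\h\big|\EE_{\w\bmod\ell}\,e(G_\h(\w)/\ell)\big|.
$$
By the theorem of Deligne, as extended by Katz \cite{Katz}, the inner average is $O(\ell^{-r/2})$ if $G_\h^*$ has rank $r$ modulo $\ell$.

The variety $\nabla G_\h^*(\w)=\mathbf{0}$ has codimension at least $n_1$ in $(\h,\w)$ modulo $\ell$, as we see on putting $\h_i=\w$. Hence the $\h$ with $r<n_1/2$ lie on a variety of bounded degree and codimension at least $n_1/2$. Thus $|\Sigma|^{2^t}\ll P^{-\eta n_1/4}$. The lemma follows, since $\eta n_1\geq 16(d+1)2^t$ for large $d$.
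\end{proof}

\begin{lem}\label{lem:approx}
There is a set $E\subset\RR/\ZZ$ with $\meas E\ll P^{-d+7\eta d}$ such that, uniformly for $\alpha\notin E$,
$$
\meas\{\alpha':(\alpha,\alpha')\text{ is not good}\}\ll P^{-d+13\eta d}.
$$
\end{lem}

\begin{proof}
Let $\cQ'\subset\cQ$ be non-empty. For each $q\in\cQ'$ let $\mathcal{A}_q$ be either $\ZZ/q\ZZ$ or the complement in it of one class modulo $\ell$. Let $R(\beta)$ count the pairs $q\in\cQ'$, $b\in\mathcal{A}_q$ with $\|\beta-b/q\|\leq P^{-d}$. Its mean value is $\overline R\asymp P^{-d}Q\,\#\cQ'$.

The sum $\sum_{b\in\mathcal{A}_q}e(hb/q)$ is $O(Q)$, and it vanishes unless $q/\ell$ divides $h$. Hence $\widehat R(h)\ll Q\tau(|h|)\min(P^{-d},|h|^{-1})$ for $h\neq 0$. Parseval's identity and Chebyshev's inequality now yield
\begin{equation}\label{eq:cheb}
\meas\{\beta:R(\beta)<\overline R/2\}\ll\frac{Q^2P^{-d+\eta d}}{\overline R^2}\ll\frac{P^{d+\eta d}}{(\#\cQ')^2}.
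\end{equation}

First take $\cQ'=\cQ$ and $\mathcal{A}_q=\ZZ/q\ZZ$, and let $E$ be the set in \eqref{eq:cheb}. It has the required measure. Now let $\alpha\notin E$. Each $q$ admits at most one residue $b_q$ with $\|\alpha-b_q/q\|\leq P^{-d}$. Hence the set $\cQ'$ of $q$ for which $b_q$ exists has $\gg P^{-d}Q\,\#\cQ\gg P^{d-6\eta d}$ elements. Apply \eqref{eq:cheb} again, to this set and $\mathcal{A}_q=\{b':b'\not\equiv b_q\bmod\ell\}$. The pair $(\alpha,\alpha')$ is good whenever $R(\alpha')>0$, and the lemma follows.
\end{proof}

\section{Back to prime points}

We can now prove Theorem \ref{t:1}. We have $N(P)=P^n\int_0^1S(\alpha)\,\mathrm{d}\alpha$, where
$$
S(\alpha)=P^{-n}\sum_{\x\in[1,P]^n}\vartheta(\x)e(\alpha F(\x)).
$$
Split the variables as $(\x,\y,\z)$, where $\x$ and $\y$ each have $n_1=\lfloor n/3\rfloor$ coordinates and $\z$ has $n_0=n-2n_1$. Define $\cS(\alpha)$ with this choice of $\z$. Clearly $S(\alpha)\ll\LL^n\cS(\alpha)$.

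Consider first the $\alpha$ with $\hgt(\alpha)>P^{\ve d}$. By Theorem \ref{t:2} and Lemma \ref{lem:approx}, those in $E$ contribute $O(\LL^CP^{-d-23\eta d})$ to the integral. Let $\Omega$ be the set of the others. Fix a smooth $\omega:\RR^{n_1}\to[0,1]$ which equals $1$ on $[0,1]^{n_1}$ and is supported in $[-2,2]^{n_1}$. Let $\mathbf{T}_\alpha$ be the matrix with entries
$$
\mathbf{T}_\alpha(\x,\y)=P^{-n_1-n_0}\omega(\x/P)\omega(\y/P)\sum_{\z\in[1,P]^{n_0}}\vartheta(\z)e(\alpha F(\x,\y,\z)).
$$
Then $S(\alpha)=\bv^T\mathbf{T}_\alpha\bv$, where $\bv=P^{-n_1/2}\vartheta\mathbf{1}_{[1,P]^{n_1}}$ has Euclidean norm $O(\LL^n)$.

We bound operator norms by Hilbert--Schmidt norms. Since the sum over $\z$ is $O(P^{n_0})$, Theorem \ref{t:2} gives
$$
\|\mathbf{T}_\alpha\|\ll\cS(\alpha)^{1/2}\ll\LL^CP^{-15\eta d}\qquad(\alpha\in\Omega).
$$
In the product $\mathbf{T}_\alpha^*\mathbf{T}_{\alpha'}$ the sum over $\x$ carries only the smooth weight $\omega^2$. We take the sums over $\z,\z'$ outside by Cauchy's inequality, and apply Lemma \ref{lem:good} with $(\y,\z)$ as the second block. The same argument applies with $\x$ and $\y$ interchanged. Thus for good pairs
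$$
\|\mathbf{T}_\alpha^*\mathbf{T}_{\alpha'}\|^{1/2}+\|\mathbf{T}_\alpha\mathbf{T}_{\alpha'}^*\|^{1/2}\ll\LL^CP^{-d-1}.
$$
The Cotlar--Stein lemma, in the integral form of Calder\'on and Vaillancourt \cite{CV}, states that
$$
\Big\|\int_\Omega\mathbf{T}_\alpha\,\mathrm{d}\alpha\Big\|\leq\sup_{\alpha\in\Omega}\int_\Omega\big(\|\mathbf{T}_\alpha^*\mathbf{T}_{\alpha'}\|^{1/2}+\|\mathbf{T}_\alpha\mathbf{T}_{\alpha'}^*\|^{1/2}\big)\,\mathrm{d}\alpha' .
$$
By Lemma \ref{lem:approx}, the right hand side is $O(\LL^C(P^{-d-1}+P^{-d+13\eta d-15\eta d}))$. Hence $\int_\Omega S(\alpha)\,\mathrm{d}\alpha\ll\LL^CP^{-d-1}$.

Next let $B$ be a large constant. On splitting the height into dyadic ranges, Theorem \ref{t:2} shows that the $\alpha$ with $\LL^B<\hgt(\alpha)\leq P^{\ve d}$ contribute $O(\LL^{C-B}P^{-d})$. Here $C$ is independent of $B$.

The remaining $\alpha$ form disjoint arcs $\alpha=b/q+\xi P^{-d}$, with $\gcd(b,q)=1$ and $q(1+|\xi|)\leq\LL^B$. On them $\hgt(\alpha)=q(1+|\xi|)$. The Siegel--Walfisz theorem and partial summation give
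\begin{equation}\label{eq:SW}
S(\alpha)=C(b,q)I(\xi)+O_B(\LL^{-3B}).
\end{equation}
To complete the series and the integral, let $X=q(1+|\xi|)$ be large. Choose an auxiliary value of $P$ with $X\leq\LL^B\leq 2X$. If $B\geq 2C$, then a comparison of \eqref{eq:SW} with Theorem \ref{t:2} shows that
$$
C(b,q)I(\xi)\ll_B X^{-5/2}.
$$
Thus $\mathfrak{S}$ and $\mathfrak{I}$ converge absolutely, and the range $X>\LL^B$ contributes $O_B(\LL^{-B/2})$ to their product. Altogether we have
$$
N(P)=\mathfrak{S}\mathfrak{I}P^{n-d}+O_B\big(P^{n-d}\LL^{-B/2}\big),
$$
which is \eqref{eq:HL}.

Finally, $\mathfrak{S}$ is an absolutely convergent product of the $p$-adic densities of zeros in $(\ZZ_p^*)^n$, and $\mathfrak{I}$ is the real density of zeros in $[0,1]^n$. Every non-trivial zero of $F$ is non-singular. Under the local hypotheses of the theorem these densities are therefore positive, by Hensel's lemma and the implicit function theorem, as in \cite[\S\S6--7]{Birch}. This proves Theorem \ref{t:1}.

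\end{document}
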